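\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,centering]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Sharp bounds for the logarithmic Sobolev constant]{Sharp diameter bounds for the logarithmic Sobolev constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The logarithmic Sobolev constant of a measure never exceeds its spectral gap, and is often smaller. We prove that in two classical settings it nevertheless obeys the same sharp lower bound. For the Dirichlet ground state measure of a convex domain of diameter $D$, with any bounded convex potential, the constant is at least $3\pi^2/D^2$. This upgrades the fundamental gap theorem of Andrews and Clutterbuck to an entropy inequality, and replaces the bound $2\pi^2/D^2$ of Gong, Li and Luo by the optimal one. Moreover, the relative excess of the constant over $3\pi^2/D^2$ is comparable to that of the gap, up to an absolute factor. The proof follows the strategy of Amato, Bucur and Fragal\`a: the cells of a convex partition collapse to segments, and on each of them the nonlinear problem is controlled by a linear Schr\"odinger operator. By a similar reduction we find the optimal logarithmic Sobolev constant under a lower Ricci bound of any sign, for every dimension and diameter.
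\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of the results}

Let $\nu$ be a probability measure on a Euclidean domain or on a Riemannian manifold. Its spectral gap $\mu_1$ and its logarithmic Sobolev constant $\alpha$ are the largest numbers such that
\[
\Var_\nu(f)\le \frac1{\mu_1}\int|\nabla f|^2\,d\nu,
\qquad
\Ent_\nu(f^2)\le \frac2{\alpha}\int|\nabla f|^2\,d\nu
\]
for all $f\in H^1_{\rm loc}\cap L^2(\nu)$, where
\[
\Var_\nu(f)=\int f^2d\nu-\Big(\int f\,d\nu\Big)^2,\qquad
\Ent_\nu(f^2)=\int f^2\log\frac{f^2}{\int f^2d\nu}\,d\nu .
\]
The second constant governs hypercontractivity, decay of entropy and Gaussian concentration, see \cite{Gr,BGL}. Linearization around the constants gives $\alpha\le\mu_1$, and the ratio $\alpha/\mu_1$ can be arbitrarily small, even for log-concave measures on an interval.

For $\mu_1$, optimal lower bounds in terms of the diameter $D$ are known in two main situations. The first is that of a Schr\"odinger operator $-\Delta+V$, with $V$ convex, on a bounded convex domain $\Om\subset\R^N$ with Dirichlet conditions. If $u_1$ is the positive normalized ground state and $\nu=u_1^2\,dx$, then $\mu_1$ is the fundamental gap $\lambda_2-\lambda_1$. Andrews and Clutterbuck \cite{AC11} proved that $\lambda_2-\lambda_1\ge 3\pi^2/D^2$, as a consequence of their estimate
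\begin{equation}\label{AC}
\big(\nabla\log u_1(y)-\nabla\log u_1(x)\big)\cdot\frac{y-x}{|y-x|}\le-\frac{2\pi}{D}\tan\frac{\pi|y-x|}{2D}\qquad\forall x\ne y\in\Om .
\end{equation}
The second situation is that of an $N$-dimensional manifold with ${\rm Ric}\ge K$. After the work of Payne-Weinberger \cite{PW} and Zhong-Yang \cite{ZY} for $K=0$, the optimal bound was identified with the eigenvalue of a one-dimensional model by Kr\"oger \cite{Kr}, Chen-Wang \cite{CW} and Bakry-Qian \cite{BQ}.

For $\alpha$ the picture has remained incomplete. Logarithmic Sobolev inequalities for ground state measures on bounded domains go back to Davies and Simon \cite{DaS}. On convex domains, the best diameter bound we know of is $\alpha\ge2\pi^2/D^2$. It was obtained by Gong, Li and Luo \cite{GLL} from \eqref{AC} and the Bakry-\'Emery criterion, which only sees the limit of \eqref{AC} as $y\to x$. On manifolds, the bound $\alpha\ge NK/(N-1)$ of \cite{BE} is sharp when $K>0$ and the diameter is maximal. In the other cases, estimates were given by Rothaus \cite{R86}, Deuschel-Stroock \cite{DeS}, Chung-Yau \cite{CY} and Wang \cite{W}, among others. Cavalletti and Mondino \cite{CM2} expressed the optimal constant as an infimum over all one-dimensional spaces with the given curvature, dimension and diameter bounds. Calderon \cite{Cal} evaluated it up to numerical factors for $N=\infty$. Both lines of research lead to the question:

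\smallskip
\centerline{\it Do the sharp diameter bounds for $\mu_1$ hold for $\alpha$ as well?}
\smallskip

Recently Amato, Bucur and Fragal\`a \cite[Theorem 1]{ABF} refined the fundamental gap theorem. For $V=0$ and $N\ge2$ they proved that
\begin{equation}\label{ABFgap}
\lambda_2-\lambda_1\ge\frac{3\pi^2}{D^2}+\overline c\,\frac{w_\Om^6}{D^8},
\end{equation}
where $w_\Om$ is the width of $\Om$ and $\overline c>0$ depends only on $N$. This suggests a second question:

\smallskip
\centerline{\it Does an excess in the fundamental gap force an excess in $\alpha$?}
\smallskip

We answer both questions affirmatively. The result for ground states is the following.

\begin{theorem}\label{t:main}
There is an absolute constant $\theta\in(0,1)$ with the following property. Let $\Om\subset\R^N$, $N\ge1$, be an open bounded convex set of diameter $D$, let $V$ be a bounded convex function on $\Om$, and let $\nu=u_1^2\,dx$. Then, for every $f\in H^1_{\rm loc}(\Om)\cap L^2(\nu)$,
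\begin{equation}\label{main}
\frac12\Ent_\nu(f^2)\le(1-\theta)\,\frac{D^2}{3\pi^2}\int_\Om|\nabla f|^2\,d\nu+\theta\,\Var_\nu(f).
\end{equation}
In particular
\begin{equation}\label{sharp}
\alpha\ge\frac{3\pi^2}{D^2},
\end{equation}
and the constant $3\pi^2$ is optimal in every dimension.
\end{theorem}

The variance term in \eqref{main} is what answers the second question.

\begin{corollary}\label{c:excess}
Under the assumptions of Theorem \ref{t:main},
\begin{equation}\label{excess}
\theta\Big(1-\frac{3\pi^2}{D^2(\lambda_2-\lambda_1)}\Big)\le1-\frac{3\pi^2}{D^2\alpha}\le1-\frac{3\pi^2}{D^2(\lambda_2-\lambda_1)} .
\end{equation}
If $V=0$ and $N\ge2$, then \eqref{sharp} is strict, and for some $c>0$ depending only on $N$
\[
\alpha\ge\frac{3\pi^2}{D^2}+c\,\frac{w_\Om^6}{D^8}.
\]
\end{corollary}

Our starting point is the central idea of \cite{ABF}. One cuts $\Om$ into convex cells which collapse to segments, observes that the weight carried by each segment inherits the whole two-point estimate \eqref{AC}, and exploits this estimate through a one-dimensional Schr\"odinger operator. In \cite{ABF} that operator arises from a linear change of unknown in an eigenvalue equation. Extremals of an entropy inequality solve a nonlinear equation, so a different link with the Schr\"odinger operator is needed.

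The one-dimensional reduction also gives the answer under curvature bounds. Let $K\in\R$, $N\in(1,\infty)$ and $k=K/(N-1)$. Let $C_k(x)$ be $\cos(\sqrt k\,x)$, $1$ or $\cosh(\sqrt{-k}\,x)$, according to the sign of $k$. For $0<D<\infty$, with $D\le\pi/\sqrt k$ if $k>0$, denote by $\overline\mu(K,N,D)$ the spectral gap of the probability measure proportional to $C_k^{N-1}dx$ on $I_D:=(-\frac D2,\frac D2)$. This is the sharp lower bound for $\mu_1$ found in \cite{Kr,CW,BQ}.

\begin{theorem}\label{t:CD}
Let $(X,d,\nu)$ be an essentially non-branching ${\sf CD}(K,N)$ space with $\nu(X)=1$ and diameter at most $D$. For instance, $X$ may be a closed connected $N$-dimensional Riemannian manifold with ${\rm Ric}\ge K$ and normalized volume. Then, for every Lipschitz function $f$,
\[
\Ent_\nu(f^2)\le\frac{2}{\overline\mu(K,N,D)}\int_X|\nabla f|^2\,d\nu ,
\]
where $|\nabla f|$ is the local Lipschitz constant. The constant is optimal for all $K,N,D$.
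\end{theorem}

\begin{remark}
Taking $f=\varphi/u_1$, inequality \eqref{sharp} says that the energy above the ground state controls the relative entropy:
\[
\int_\Om\big(|\nabla\varphi|^2+V\varphi^2\big)-\lambda_1\ge\frac{3\pi^2}{2D^2}\int_\Om\varphi^2\log\frac{\varphi^2}{u_1^2}
\qquad\forall\varphi\in H^1_0(\Om),\ \|\varphi\|_{L^2}=1 .
\]
For an interval and $V=0$, this is an ultraspherical inequality of Mueller and Weissler \cite{MW}.
\end{remark}

\begin{remark}
We do not compute $\theta$. The exponent $6$ in Corollary \ref{c:excess} is taken from \eqref{ABFgap}, and we do not claim that it is optimal. By \eqref{excess}, the admissible exponents are the same for $\alpha$ and for the gap. An earlier bound for $\alpha$ which mixes the spectral gap with a geometric quantity, with weights depending on the dimension, is due to Rothaus \cite{R86}.
\end{remark}

{\bf Plan of the proof.} Theorem \ref{t:main} is obtained in three stages.

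\smallskip
{\it I. From the entropy to a linear operator.} Take $D=\pi$. On a segment with weight $p$, set $\psi=-\frac12(\log p)'$. As in \cite{R81}, a failure of the inequality produces an extremal $e^g$, where $g$ solves an equation containing the term $(g')^2$. We differentiate this equation and test it with $(g')^3$ against the {\it Lebesgue} measure. The quadratic term disappears, and what remains is the quadratic form of $-\frac{d^2}{dx^2}+2\psi'$ evaluated at $z=(g')^2$. (Powers of the derivative were used as multipliers for linear model equations in \cite{FLL}.) The first Dirichlet eigenvalue of this operator was shown to be at least $4$ in \cite[Section 2]{ABF}, by stratified rearrangement. This gives the constant $3$.

\smallskip
{\it II. Stability.} To gain the variance term, we prove a stable version of that eigenvalue bound: a function whose deficit is $\delta$ lies within distance $C\sqrt\delta$ of a translate of $\cos^2x$. The equation then determines $\psi$ up to two parameters, one of which is the amplitude of $g$. The two-point estimate forces both to be $O(\sqrt\delta)$, which is small enough to close the argument.

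\smallskip
{\it III. Summing over the cells.} We choose cells on which $f^2$ has the same mean as on the whole domain. Entropy and energy are then additive over the cells, while the variance is superadditive. So the one-dimensional inequalities add up to \eqref{main} with no loss in the dimension.

\smallskip
Stages I and II occupy Section \ref{s:1d}. The partitions are described in Section \ref{s:part}, and Theorem \ref{t:main} and Corollary \ref{c:excess} are proved in Section \ref{s:loc}. Theorem \ref{t:CD} is proved in Section \ref{s:CD}. The Appendix contains the construction of the one-dimensional extremals.

\section{The one-dimensional entropy inequality}\label{s:1d}

When $\nu=p\,dx$ we write $\Var_p$ and $\Ent_p$. The next definition extends the class of weights considered in \cite{ABF}.

\begin{definition}\label{d:adm}
Let $\overline\psi$ be a smooth odd function on $I_D$. A probability density $p$ on an interval $I$ with $|I|\le D$ is {\it $\overline\psi$-admissible} if $\log p$ is locally Lipschitz in the interior of $I$, and $\psi:=-\frac12(\log p)'$ satisfies
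\begin{equation}\label{mod}
\psi(y)-\psi(x)\ge2\,\overline\psi\Big(\frac{y-x}2\Big)
\end{equation}
for all $x<y$ outside a negligible subset of $I$. It is {\it regular} if, in addition, $I$ is compact, $|I|<D$, and $p$ is smooth and positive on $I$.
\end{definition}

\begin{remark}\label{r:reg}
Condition \eqref{mod} is preserved by translations and reflections of $p$, and by mollification of $\log p$. Restricting to compact subintervals, mollifying and normalizing, we see that every admissible weight is an $L^1$ limit of regular ones. For a fixed Lipschitz $f$, the quantities $\int (f')^2p$, $\Var_p(f)$ and $\Ent_p(f^2)$ pass to this limit. Hence it is enough to prove our inequalities for regular weights.
\end{remark}

In the rest of this section $D=\pi$ and $\overline\psi=\tan$. The letter $C$ and the symbol $O(\cdot)$ refer to absolute constants.

\begin{theorem}\label{t:1d}
There is an absolute constant $\theta\in(0,1)$ such that, for every $\tan$-admissible weight $p$ and every Lipschitz function $f$,
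\begin{equation}\label{1d}
\frac32\Ent_p(f^2)\le(1-\theta)\int_I(f')^2p+3\theta\Var_p(f).
\end{equation}
\end{theorem}

The proof rests on the two statements below. For a regular weight and $z\in H^1_0(I)$, set
\[
Q(z):=\int_I\big((z')^2+2\psi'z^2-4z^2\big)\,dx .
\]

\begin{lemma}\label{l:id}
Let $p$ be regular, let $F$ be smooth, and let $g$ be a smooth solution of
\begin{equation}\label{eq}
g''+(g')^2-2\psi g'+F(g)=0\ \text{ in }I,\qquad g'=0\ \text{ on }\partial I .
\end{equation}
Then $z=(g')^2$ satisfies $Q(z)=\frac43\int_I\big(F'(g)-3\big)z^2$.
\end{lemma}

\begin{proof}
The function $v=g'$ vanishes on $\partial I$ and solves
\[
v''+2vv'-2\psi v'-2\psi'v+F'(g)v=0 .
\]
Multiply by $v^3$ and integrate. Since $\int v^4v'=0$ and $-2\int\psi v^3v'=\frac12\int\psi'v^4$, we obtain
\[
\int_IF'(g)v^4=3\int_Iv^2(v')^2+\frac32\int_I\psi'v^4=\frac34\int_I\big((z')^2+2\psi'z^2\big).\qedhere
\]
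\end{proof}

Let now $z\in H^1_0(I)$ be nonnegative, extended by zero to $\R$, and let $\mathcal C(t)$ be the family of connected components of $\{z>t\}$. For $J=(a,b)\subset I$ put
\[
e(J):=\psi(b)-\psi(a)-2\tan\frac{|J|}2\ge0 .
\]
By the layer cake formula, $Q(z)=R(z)+S(z)$, where
\begin{align*}
R(z)&:=\int\big((z')^2-4z^2\big)\,dx+\int_0^\infty8t\sum_{J\in\mathcal C(t)}\tan\frac{|J|}2\,dt,\\
S(z)&:=\int_0^\infty4t\sum_{J\in\mathcal C(t)}e(J)\,dt\ \ge0 .
\end{align*}
The functional $R$ does not depend on the weight. We set $Z(x):=\cos^2x$ on $I_\pi$, and $Z:=0$ elsewhere.

\begin{proposition}\label{p:stab}
Let $|I|<\pi$, and let $z\in H^1_0(I)$ be nonnegative with $\int z^2=\int Z^2$. Then $R(z)\ge0$, and there is $x_0\in\R$ such that
\[
\|z(\cdot+x_0)-Z\|^2_{H^1(\R)}\le C\,R(z).
\]
\end{proposition}

In particular $Q\ge0$, which is the eigenvalue bound of \cite{ABF}. We deduce the theorem first, and prove the proposition afterwards.

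\begin{proof}[Proof of Theorem \ref{t:1d}]
Let $\theta\in(0,\frac12]$ be small. No constant $C$ below depends on $\theta$. Assume that \eqref{1d} fails for a regular weight $p$. By Lemma \ref{l:ext} in the Appendix, with $\beta=3$, problem \eqref{eq} has a nonconstant solution $g$ with $\int e^gp=1$ and
\begin{equation}\label{F}
F(t)=\frac3{1-\theta}\big(t-\theta(1-e^{-t})-\sigma\big),\qquad\sigma=\int_Ige^gp .
\end{equation}
Note that $F'(t)-3=\frac{3\theta}{1-\theta}(1-e^{-t})$. Write $g'=\e v$, with $\e>0$ chosen so that $z:=v^2$ satisfies $\int z^2=\int Z^2$. Lemma \ref{l:id} gives
\begin{equation}\label{delta}
\delta:=Q(z)=\frac{4\theta}{1-\theta}\int_I(1-e^{-g})z^2\le C\theta .
\end{equation}
Both $R(z)$ and $S(z)$ lie in $[0,\delta]$. After a translation, Proposition \ref{p:stab} yields
\begin{equation}\label{close}
\|z-Z\|_{H^1(\R)}\le C\sqrt\delta .
\end{equation}
Since $|I|<\pi$, we have $z\neq Z$, and therefore $\delta>0$.

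\smallskip
{\it Step 1: the shape of $g$.} By \eqref{close}, $\int_{\R\setminus I}(Z')^2\le C\delta$. Together with $|I|<\pi$, this shows that the endpoints of $I$ are within $C\delta^{1/3}$ of $\pm\frac\pi2$. Put $r=\frac\pi2-|x|$. As $z-Z$ vanishes for $r\le-C\delta^{1/3}$, the Cauchy-Schwarz inequality gives
\[
|z-Z|\le C\sqrt\delta\,\big(|r|+\delta^{1/3}\big)^{1/2}.
\]
For $r\ge0$ we have $Z\ge(2r/\pi)^2$. Hence, for a large absolute constant $C_1$, we have $z\ge Z/2>0$ on the interval $\{r\ge C_1\delta^{1/3}\}$. Up to a reflection, $v>0$ on this interval, and there
\[
|v-\cos x|\le\frac{|z-Z|}{\cos x}\le C\sqrt{\delta/r}.
\]
The rest of $I$ has measure at most $C\delta^{1/3}$, and on it $|v|+|\cos x|\le C\delta^{1/3}$. Thus $\int_I|v-\cos x|\le C\sqrt\delta$. Since $\int e^gp=1$, the function $g$ vanishes somewhere. We conclude that
\begin{equation}\label{shape}
|g(x)-g(0)-\e\sin x|\le C\e\sqrt\delta\quad\text{and}\quad|g(x)|\le C\e\qquad\forall x\in I .
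\end{equation}
On $H:=[-\frac\pi3,\frac\pi3]\subset I$ we have $z\ge\frac18$, so \eqref{close} also gives
\begin{equation}\label{closeH}
\|v-\cos\|_{H^1(H)}\le C\sqrt\delta .
\end{equation}
At this point we have no bound on $\e$.

\smallskip
{\it Step 2: the shape of $\psi$.} The integral in \eqref{delta} is positive, and $1-e^{-g}\le g$. Hence
\[
\int_I|1-e^{-g}|z^2\le2\int_I(1-e^{-g})^+z^2\le C\e ,
\]
and consequently $\int_H|F'(g)-3|\le C\theta\e$. Set
\[
\kappa:=F(g(0))/\e,\qquad\Lambda:=\e+|\kappa| .
\]
For $x\in H$ we obtain
\[
\frac{F(g(x))}\e=\kappa+\int_0^xF'(g)v=\kappa+3\sin x+O(\sqrt\delta+\theta\e).
\]
Equation \eqref{eq} reads $2\psi=v'/v+\e v+F(g)/(\e v)$. Using \eqref{closeH} and $\delta\le C\theta$, we find that $\chi:=\psi-\tan$ satisfies on $H$
\begin{equation}\label{chi}
2\chi=\e\cos x+\frac\kappa{\cos x}+\rho,\qquad\|\rho\|_{L^2(H)}\le C\big(\sqrt\delta+\sqrt\theta\,\Lambda\big).
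\end{equation}
In particular $\|\chi\|_{L^2(H)}\le C(\sqrt\delta+\Lambda)$.

\smallskip
{\it Step 3: $\Lambda\le C\sqrt\delta$.} Let $\chi_e$ and $\chi_o$ be the even and odd parts of $\chi$. Condition \eqref{mod} for the pair $(-s,s)$ says that $\chi_o(s)\ge0$ for $s\in[0,\frac\pi3]$. We first show that $\chi_o$ is small.

Let $\Xi(t):=((t-\frac13)^+)^2$. By \eqref{close}, both $\Xi(z)$ and $\Xi(Z)$ belong to $H^1_0(H)$, and their distance in this space is at most $C\sqrt\delta$. For $J=(a,b)\subset H$ we have $\tan b-\tan a\ge2\tan\frac{|J|}2$, so that $\int_J\chi'\le e(J)$. Since $0\le\Xi'(t)\le2t$,
\[
\int_H\Xi(z)\chi'\le\int_0^\infty\Xi'(t)\sum_{J\in\mathcal C(t)}e(J)\,dt\le\frac12S(z)\le\frac\delta2 .
\]
Integrating by parts, we deduce
\[
2\int_0^{\pi/3}|(\Xi\circ Z)'|\,\chi_o=\int_H\Xi(Z)\chi'\le\frac\delta2+C\sqrt\delta\,\|\chi\|_{L^2(H)} .
\]
On $G:=[\frac\pi6,\frac\pi4]$ the function $|(\Xi\circ Z)'|$ is bounded away from zero. Therefore
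\begin{equation}\label{odd}
\delta_1:=\int_G\chi_o\le C\big(\delta+\sqrt\delta\,\Lambda\big).
\end{equation}

Next we show that $\chi_e$ is almost constant. Let $\tau>0$ and $s,s+\tau\in G$. Apply \eqref{mod} to the pairs $(-s,s+\tau)$ and $(-s-\tau,s)$. Since $\tan s+\tan(s+\tau)-2\tan(s+\frac\tau2)\le C\tau^2$, we get
\[
\chi(s+\tau)-\chi(-s)\ge-C\tau^2,\qquad\chi(s)-\chi(-s-\tau)\ge-C\tau^2 ,
\]
that is,
\begin{equation}\label{even}
|\chi_e(s+\tau)-\chi_e(s)|\le\chi_o(s)+\chi_o(s+\tau)+C\tau^2 .
\end{equation}
The functions $1$, $\cos$, $1/\cos$ are linearly independent on $G$. So we can fix smooth functions $\zeta_1,\zeta_2$, supported in the interior of $G$, such that the matrix with rows $\big(\int\zeta_i'\cos,\int\zeta_i'/\cos\big)$ is invertible. Put $\zeta_i^\tau(s):=(\zeta_i(s)-\zeta_i(s-\tau))/\tau$. For $\tau$ below an absolute constant $\tau_0$, these functions are supported in $G$ and uniformly bounded, and the matrix with $\zeta_i^\tau$ in place of $\zeta_i'$ has a uniformly bounded inverse. By \eqref{even},
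\[
\Big|\int\zeta_i^\tau\chi_e\Big|=\Big|\int\zeta_i(s)\,\frac{\chi_e(s+\tau)-\chi_e(s)}\tau\,ds\Big|\le C\Big(\frac{\delta_1}\tau+\tau\Big).
\]
We insert the even part of \eqref{chi}, invert the matrix, and optimize over $\tau\in(0,\tau_0)$. With \eqref{odd}, this gives
\[
\Lambda\le C\big(\sqrt{\delta_1}+\delta_1+\|\rho\|_{L^2(H)}\big)\le C\big(\sqrt\delta+\delta^{1/4}\Lambda^{1/2}+\sqrt\theta\,\Lambda\big).
\]
For small $\theta$, Young's inequality yields $\Lambda\le C\sqrt\delta$.

\smallskip
{\it Step 4: conclusion.} By Step 3 and \eqref{shape}, $|g|\le C\sqrt\delta$ on $I$. Hence
\[
\sigma=\int_I(ge^g-e^g+1)p=O(\delta),
\]
and \eqref{F} gives $F(g(0))=3g(0)+O(\delta)$. On the other hand $F(g(0))=\kappa\e=O(\delta)$, so $g(0)=O(\delta)$. By \eqref{close} and the evenness of $Z$, we also have $\int z^2\sin x=O(\sqrt\delta)$. Thus \eqref{shape} shows that $\int gz^2=O(\delta)$. Returning to \eqref{delta},
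\[
0<\delta\le\frac{4\theta}{1-\theta}\int_Igz^2\le C\theta\,\delta .
\]
This is impossible when $\theta$ is smaller than an absolute constant.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:stab}]
We centre $I$ at the origin. The tangent is superadditive, so the sum of $\tan\frac{|J|}2$ over the components of an open subset of $I$ increases with the subset, and is at most $\tan\frac{|I|}2$. It follows that the last term of $R$ is continuous under uniform convergence, and that $R$ is continuous in $H^1_0(I)$. We may therefore assume that $z$ is piecewise affine and positive inside $I$, with pairwise distinct values at the interior nodes.

\smallskip
{\it Step 1: reduction to a single bump.} As in \cite{ABF}, we follow the components of $\{z>t\}$ as $t$ increases from $0$. However, whenever the component we are following splits in two, we keep only the longer part. This produces nested intervals $J_0(t)$, which are eventually empty. It also produces disjoint discarded intervals $E_1,\dots,E_n$, at levels $t_1<\dots<t_n$. Their lengths $\ell_i$ satisfy $\ell_i\le|J_0(t_i)|$, and hence $\ell_i\le\frac\pi2$.

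Let $\hat z:=t_i$ on $E_i$ and $\hat z:=z$ elsewhere, so that $\{\hat z>t\}=J_0(t)$. Put $y:=z-\hat z\ge0$. The components of $\{z>t\}$ other than $J_0(t)$ fill the set $\{\hat z\le t<z\}$. Since $\tan s\ge s$, they contribute at least $2\int(z^2-\hat z^2)$ to the last term of $R(z)$. Therefore
\[
R(z)-R(\hat z)\ge\sum_i\int_{E_i}\big((y')^2-2y^2-4t_iy\big).
\]
As $y\in H^1_0(E_i)$, we have $\int_{E_i}y^2\le\frac14\int_{E_i}(y')^2$ and $\big(\int_{E_i}y\big)^2\le\frac{\ell_i^3}{12}\int_{E_i}(y')^2$. By Young's inequality,
\begin{equation}\label{prune}
R(z)-R(\hat z)\ge\frac14\int(y')^2-\frac43\sum_it_i^2\ell_i^3 .
\end{equation}

Let $z^*$ be the symmetric decreasing rearrangement of $\hat z$. Then $R(\hat z)=R(z^*)+P$, where $P:=\int(\hat z')^2-\int(z^{*\prime})^2\ge0$, and
\begin{equation}\label{sym}
R(z^*)=\int_{I_\pi}\Big((z^{*\prime})^2+\Big(\frac2{\cos^2x}-4\Big)(z^*)^2\Big)=\int_{I_\pi}\big(z^{*\prime}+2z^*\tan x\big)^2 .
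\end{equation}
The function $z^*$ equals $t_i$ where $|J_0(t_i)|\le2|x|\le|J_0(t_i)|+\ell_i$. Since $|J_0(t_i)|\ge\ell_i$,
\[
R(z^*)\ge\sum_i8t_i^2\int_{\ell_i/2}^{\ell_i}x^2\,dx=\frac73\sum_it_i^2\ell_i^3 .
\]
Combining this with \eqref{prune}, we arrive at
\begin{equation}\label{three}
\delta:=R(z)\ge\frac14\int(y')^2+P+\frac37R(z^*)\ge0 .
\end{equation}

\smallskip
{\it Step 2: the symmetric profile.} The quadratic form in \eqref{sym} is nonnegative on $H^1_0(I_\pi)$, its spectrum is discrete, and its kernel is spanned by $Z$. Hence it controls the square of the $H^1$ norm on the $L^2$-orthogonal complement of $Z$. By \eqref{three}, $\|z^*-AZ\|_{H^1}\le C\sqrt\delta$ for some $A\ge0$. Moreover $\|z^*\|_{L^2}=\|z-y\|_{L^2}=\|Z\|_{L^2}+O(\sqrt\delta)$. So $A=1+O(\sqrt\delta)$, and
\begin{equation}\label{zstar}
\|z^*-Z\|_{H^1}\le C\sqrt\delta .
\end{equation}

\smallskip
{\it Step 3: the centres of the level sets.} We complete the family $J_0(t)$ to a nested family of intervals with endpoints $x_\pm(s)=c(s)\pm s$, $0\le s\le\frac\pi2$. To do so, we let one endpoint run along $E_i$ at the level $t_i$, and we put $c(s)=0$ for $s\ge|I|/2$. The function $c$ is piecewise affine, $|c'|\le1$, and $|c'|<1$ wherever $z^{*\prime}\ne0$. Since $\hat z(x_\pm(s))=z^*(s)$, a change of variables gives
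\begin{equation}\label{P}
P=\sum_\pm\int_0^{\pi/2}\big|\hat z'(x_\pm)\mp z^{*\prime}\big|^2(1\pm c')\,ds=\int_0^{\pi/2}\frac{2(z^{*\prime})^2(c')^2}{1-(c')^2}\,ds ,
\end{equation}
where the integrands are understood to vanish when $z^{*\prime}=0$. From \eqref{three}, \eqref{zstar}, \eqref{P} and $|c'|\le1$ we get
\[
\int_0^{\pi/2}\sin^2(2s)\,(c')^2\,ds\le C\delta .
\]
Let $x_0:=c(\frac\pi4)$. We apply Hardy's inequality $\int_0^a\varphi^2\le4\int_0^as^2(\varphi')^2$, valid when $\varphi(a)=0$, on each half of $(0,\frac\pi2)$. It gives $\int_0^{\pi/2}(c-x_0)^2\le C\delta$. As $c$ is $1$-Lipschitz and $c(\frac\pi2)=0$, this implies $|x_0|^3\le C\delta$.

Finally, $Z'$ is odd and $2$-Lipschitz on $\R$, so that
\[
|\hat z'(x_\pm)-Z'(x_\pm-x_0)|\le|\hat z'(x_\pm)\mp z^{*\prime}(s)|+|z^{*\prime}(s)-Z'(s)|+2|c(s)-x_0| .
\]
We square, integrate against $(1\pm c')\,ds$, and add the two signs. The result is $\int_{I_\pi}|\hat z'-Z'(\cdot-x_0)|^2\le C\delta$. The same integral over $\R\setminus I_\pi$ is at most $C|x_0|^3\le C\delta$. Since $\int(y')^2\le4\delta$, the Poincar\'e inequality on $(-\pi,\pi)$ completes the proof.
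\end{proof}

\section{Partitions \`a la Payne-Weinberger for the entropy}\label{s:part}

We use the following classical fact, obtained by repeated bisection; see \cite{PW,Beb} and \cite[Section 3]{ABF}.

\smallskip
{\it Let $U\subset\R^N$ be a convex body, and let $\varphi$ be continuous on $U$ with $\int_U\varphi\,dx=0$. For every $\e>0$, $U$ is the union of finitely many convex bodies $U_i$ with disjoint interiors, such that $\int_{U_i}\varphi\,dx=0$ and each $U_i$ lies within distance $\e$ of a line.}
\smallskip

We shall take $\varphi=(f^2-1)p$, where $f^2$ has mean $1$ with respect to $p$. On every cell the entropy of $f^2$ is then the mean of the same function, $f^2\log f^2$. The passage to the limit is contained in the next lemma, which is a form of the localization lemma of \cite{LS}.

\begin{lemma}\label{l:cell}
Let $U$ be a convex body and $p$ a positive continuous probability density on $U$. Let $f,\Phi$ be continuous on $U$, with $\int_Uf^2p=1$. Then there is a probability measure $\nu_0$ on $U$ such that
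\[
\int f^2\,d\nu_0=1,\qquad\int\Phi\,d\nu_0\le\int_U\Phi\,p ,
\]
and which is either a Dirac mass, or has density $hp$ with respect to length on a segment, with $h$ log-concave and positive inside the segment.
\end{lemma}

\begin{proof}
Take the above partition with $\varphi=(f^2-1)p$ and $\e=1/n$. The $p$-weighted mean of $\Phi$ on $U$ is a convex combination of its $p$-weighted means on the cells. So on some cell $U^n$ this mean is at most $\int_U\Phi p$, while the mean of $f^2$ equals $1$.

Along a subsequence, $U^n$ converges in the Hausdorff distance to a point or a segment, and the normalized Lebesgue measure on $U^n$ converges weakly to a probability measure $m$. By Borell's theorems \cite{Bor}, $m$ is log-concave, and hence is either a Dirac mass or has a log-concave density on a segment. The measure $\nu_0:=p\,m/\int p\,dm$ has the required properties.
\end{proof}

\section{The localized inequality and the excess of the constant}\label{s:loc}

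Only the modulus of log-concavity of the weight matters in the argument. The following statement therefore applies also to the normalized restriction of $u_1^2$ to any open convex subset of $\Om$.

\begin{proposition}\label{p:loc}
Let $\omega\subset\R^N$ be an open convex set of diameter at most $D$. Let $p\in C^1(\omega)$ be a positive probability density such that
\begin{equation}\label{modN}
\big(\nabla\log p(y)-\nabla\log p(x)\big)\cdot\frac{y-x}{|y-x|}\le-\frac{4\pi}D\tan\frac{\pi|y-x|}{2D}\qquad\forall x\ne y\in\omega .
\end{equation}
Then \eqref{main} holds on $\omega$ for $\nu=p\,dx$, with the constant $\theta$ of Theorem \ref{t:1d}.
\end{proposition}

\begin{proof}
By scaling we take $D=\pi$. We first replace $\omega$ by a convex body $U\subset\omega$, we normalize $p$ on $U$, and we consider a function $f$ which is smooth near $U$, with $\int_Uf^2p=1$. Put $\overline f:=\int_Ufp$ and
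\[
\Phi:=(1-\theta)|\nabla f|^2+3\theta(f-\overline f)^2-\frac32f^2\log f^2 .
\]
The claim is that $\int_U\Phi p\ge0$. It suffices to show that $\int\Phi\,d\nu_0\ge0$ for the measure given by Lemma \ref{l:cell}.

If $\nu_0$ is the Dirac mass at $x$, then $f^2(x)=1$, and so $\Phi(x)\ge0$. Otherwise $\nu_0$ has density $hp$ on a segment, which we parametrize by arc length. By \eqref{modN}, the function $-\frac12(\log p)'$ satisfies \eqref{mod} with $\overline\psi=\tan$. The function $-\frac12(\log h)'$ is nondecreasing. Hence $hp$ is $\tan$-admissible. Moreover
\[
|\nabla f|\ge|f'|,\qquad\int(f-\overline f)^2d\nu_0\ge\Var_{\nu_0}(f),\qquad\int f^2\log f^2\,d\nu_0=\Ent_{\nu_0}(f^2).
\]
Thus Theorem \ref{t:1d} gives $\int\Phi\,d\nu_0\ge0$.

For $f\in H^1_{\rm loc}(\omega)\cap L^2(\nu)$, the inequality on $U$ follows by mollification. We then let $U$ increase to $\omega$. In both limits the entropy is handled by Fatou's lemma, because $t\log t$ is bounded from below.
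\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Estimate \eqref{AC} is given by \cite[Theorem 1.5]{AC11} for smooth strictly convex domains. It extends to our setting by approximating $\Om$ from inside and $V$ by smooth convex functions, since the ground states converge in $C^1_{\rm loc}(\Om)$. Hence $p=u_1^2$ satisfies \eqref{modN}, and \eqref{main} follows from Proposition \ref{p:loc}.

Write $\gamma:=\lambda_2-\lambda_1=\mu_1$ and $\gamma_0:=3\pi^2/D^2$. Bounding the variance in \eqref{main} by $\gamma^{-1}\int|\nabla f|^2d\nu$, we obtain
\begin{equation}\label{harm}
\frac1\gamma\le\frac1\alpha\le\frac{1-\theta}{\gamma_0}+\frac\theta\gamma .
\end{equation}
Since $\gamma\ge\gamma_0$ by \cite{AC11}, this proves \eqref{sharp}. For $V=0$ and $\Om=(0,1)\times(0,\e)^{N-1}$ with $\e<1$, we have $\alpha\le\gamma=3\pi^2$, while $D\to1$ as $\e\to0$. So the constant is optimal.
\end{proof}

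\begin{proof}[Proof of Corollary \ref{c:excess}]
Multiplying \eqref{harm} by $\gamma_0$ and subtracting from $1$ gives \eqref{excess}. Let $V=0$ and $N\ge2$. By \eqref{ABFgap}, $\gamma\ge\gamma_0(1+\eta)$, where $\eta:=\frac{\overline c}{3\pi^2}(w_\Om/D)^6\le\frac{\overline c}{3\pi^2}$. Therefore
\[
\alpha-\gamma_0\ge\theta\alpha\Big(1-\frac{\gamma_0}\gamma\Big)\ge\theta\gamma_0\,\frac\eta{1+\eta}\ge\frac{3\pi^2\theta\,\overline c}{3\pi^2+\overline c}\ \frac{w_\Om^6}{D^8}.\qedhere
\]
\end{proof}

\section{The curvature-dimension case}\label{s:CD}

The multiplier $(g')^3$ of Lemma \ref{l:id} is adapted to the modulus $\tan$. For a general modulus we treat the one-dimensional problem with the two-point maximum principle of Andrews-Clutterbuck \cite{AC11,AC13}, in the elliptic form due to Ni \cite{Ni}. The quadratic term in \eqref{eq} again drops out. A similar cancellation underlies the use of reflection coupling for Hamilton-Jacobi-Bellman equations, see \cite{Con}.

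\begin{theorem}\label{t:comp}
Let $\overline p$ be a smooth, positive, even probability density on $I_D$, with spectral gap $\overline\mu$, and let $\overline\psi=-\frac12(\log\overline p)'$. Then, for every $\overline\psi$-admissible weight $p$ and every Lipschitz function $f$,
\[
\frac{\overline\mu}2\,\Ent_p(f^2)\le\int_I(f')^2p .
\]
\end{theorem}

\begin{proof}
By Remark \ref{r:reg} we may assume that $p$ is regular. If the inequality fails, it also fails with $\overline\mu$ replaced by some $\beta\in(0,\overline\mu)$. Lemma \ref{l:ext}, with $\theta=0$, then gives a nonconstant solution $g$ of \eqref{eq} with $F(t)=\beta(t-\sigma)$.

Fix $\beta_1\in(\beta,\overline\mu)$, and consider the equation
\begin{equation}\label{ode}
\phi''-2\overline\psi\phi'+\beta_1\phi=0 .
\end{equation}
Its solution with $\phi(0)=0$ and $\phi'(0)=1$ is odd, and has $\phi'>0$ on $[0,\frac D2)$. Indeed, if $\phi'(s_0)=0$, we could extend $\phi|_{[-s_0,s_0]}$ by constants to $I_D$. The extension would have zero mean and Rayleigh quotient at most $\beta_1<\overline\mu$ for the weight $\overline p$. By continuous dependence on the initial value, \eqref{ode} also has a solution with $\phi(0)>0$ and $\phi'>0$ on $[0,|I|/2]$. We use the latter solution.

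Let
\[
M:=\max_{x,y\in I}\frac{g(y)-g(x)}{2\phi(|y-x|/2)}>0 .
\]
The maximum is attained at a pair with $x\ne y$, and up to a reflection $x<y$. Put $s=\frac{y-x}2$. The function $g(y)-g(x)-2M\phi(\frac{y-x}2)$ has a local maximum, equal to zero, at this pair. Neither point lies on $\partial I$: there $g'=0$, while $\phi'(s)>0$, so moving the point inwards would increase the function. The first and second order conditions give
\[
g'(x)=g'(y)=M\phi'(s),\qquad g''(y)-g''(x)\le2M\phi''(s).
\]
We subtract \eqref{eq} at $x$ from \eqref{eq} at $y$. The terms $(g')^2$ cancel, and \eqref{mod} and \eqref{ode} yield
\begin{align*}
2M\beta\phi(s)&=g''(x)-g''(y)+2M\phi'(s)\big(\psi(y)-\psi(x)\big)\\
&\ge2M\big(-\phi''(s)+2\overline\psi(s)\phi'(s)\big)=2M\beta_1\phi(s).
\end{align*}
This contradicts $\beta<\beta_1$.
\end{proof}

\begin{remark}
If $\overline\psi$ is convex on $[0,\frac D2)$, then $\overline\psi{}'$ is a nondecreasing function of $|x|$, and so $\overline p$ itself is $\overline\psi$-admissible. In this case Theorem \ref{t:comp} shows that $\alpha=\mu_1$ for $\overline p$. Examples are the weights proportional to $e^{-ax^4+bx^2}$ on $I_D$, with $a\ge0$ and $b\in\R$.
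\end{remark}

In curved spaces, the collapsed cells are replaced by the needle decomposition. It is due to Klartag \cite{Kl} for manifolds, and to Cavalletti and Mondino \cite[Theorem 5.1]{CM1} in the following generality.

\smallskip
{\it Let $X$ be as in Theorem \ref{t:CD}, and let $\varphi\in L^1(\nu)$ have zero mean. Then $\nu=\nu|_Y+\int\nu_q\,d\mathfrak q(q)$, where $\varphi=0$ a.e.\ on $Y$. For $\mathfrak q$-a.e.\ $q$, $\nu_q$ is a probability measure on a minimizing geodesic, and $\int\varphi\,d\nu_q=0$. Its density with respect to arc length is $u^{N-1}$, where $u$ is positive and continuous in the interior of the geodesic, and $u''+ku\le0$ in the sense of distributions.}

\begin{proof}[Proof of Theorem \ref{t:CD}]
We first prove the inequality for a weight $p=u^{N-1}$ as above. By restricting to compact subintervals and mollifying $u$, we may assume that $u$ is smooth and positive on a compact interval of length less than $D$. Then $\xi:=-u'/u$ satisfies $\xi'\ge\xi^2+k$. Given $x<y$, put $s=\frac{y-x}2$ and $\eta(t)=C_k(t-\frac{x+y}2)/C_k(s)$. Since $\eta(x)=\eta(y)=1$ and $\eta''=-k\eta$,
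\[
\xi(y)-\xi(x)=\int_x^y(\xi\eta^2)'\ge\int_x^y\big(k\eta^2+\xi^2\eta^2+2\xi\eta\eta'\big)\ge\int_x^y\big(k\eta^2-(\eta')^2\big)=-2\,\frac{C_k'(s)}{C_k(s)} .
\]
As $\psi=\frac{N-1}2\xi$, this is \eqref{mod} for $\overline p$ proportional to $C_k^{N-1}$. So Theorem \ref{t:comp} applies with $\overline\mu=\overline\mu(K,N,D)$.

Let now $f$ be Lipschitz on $X$ with $\int f^2d\nu=1$, and take the needle decomposition for $\varphi=f^2-1$. The function $f^2\log f^2$ vanishes a.e.\ on $Y$, and the derivative of $f$ along a geodesic is bounded by $|\nabla f|$. Hence
\[
\Ent_\nu(f^2)=\int\Ent_{\nu_q}(f^2)\,d\mathfrak q\le\frac2{\overline\mu}\iint|\nabla f|^2\,d\nu_q\,d\mathfrak q\le\frac2{\overline\mu}\int_X|\nabla f|^2\,d\nu .
\]

The closure of $I_D$, with weight proportional to $C_k^{N-1}$, satisfies the assumptions and has $\alpha\le\mu_1=\overline\mu$. This proves optimality. For integer $N$ the constant is optimal even among closed Riemannian manifolds, because the bound for $\mu_1$ is, see \cite{Kr,AC13}.
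\end{proof}

\section{Appendix}

The following lemma adapts the variational argument of Rothaus \cite{R81}.

\begin{lemma}\label{l:ext}
Let $p$ be a smooth positive probability density on a compact interval $I$, and let $\beta>0$ and $\theta\in[0,1)$. Assume that
\[
\mathcal J(f):=(1-\theta)\int_I(f')^2p+\beta\theta\Var_p(f)-\frac\beta2\Ent_p(f^2)
\]
is negative for some $f\in H^1(I)$. Then \eqref{eq} has a smooth nonconstant solution $g$ with $\int_Ie^gp=1$, where
\[
F(t)=\frac\beta{1-\theta}\big(t-\theta(1-e^{-t})-\sigma\big),\qquad\sigma=\int_Ige^gp .
\]
\end{lemma}

\begin{proof}
We minimize $\mathcal J$ under the constraint $\int f^2p=1$. On this set,
\[
\Ent_p(f^2)\le\log\|f\|_\infty^2\le C(p)+\log\Big(1+\int_I(f')^2p\Big).
\]
So minimizing sequences are bounded in $H^1(I)$ and relatively compact in $C(I)$, and a minimizer $f$ exists. Since $\mathcal J(|f|)\le\mathcal J(f)$, we may assume $f\ge0$. The minimum is negative, so $f$ is not constant. Put $\overline f=\int fp>0$. For some multiplier $\lambda$, the function $f$ is a $C^2$ solution of
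\begin{equation}\label{EL}
(1-\theta)(f''-2\psi f')-\beta\theta(f-\overline f)+\beta f\log f+\lambda f=0,\qquad f'=0\ \text{ on }\partial I .
\end{equation}

Suppose that $f(x_1)=0$ for some $x_1\in I$. Then $f'(x_1)=0$ and $f''(x_1)\ge0$. If $\theta>0$, this contradicts \eqref{EL}. If $\theta=0$, Osgood's uniqueness criterion, which applies to $t\log t$, gives $f\equiv0$, again a contradiction. Thus $f$ is positive, and hence smooth.

Dividing \eqref{EL} by $(1-\theta)f$, we see that $g:=\log(f/\overline f)$ solves \eqref{eq} with $F$ as stated, for some constant $\sigma$. This equation can be written as $(p\,(e^g)')'+F(g)e^gp=0$. Integrating over $I$ and using $\int e^gp=1$, we find $\sigma=\int ge^gp$.
\end{proof}

\end{document}
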